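\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dA}{\mathsf{d}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\VDW}{V_{\rm DW}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Macroscopic tunneling in trapped Bose gases]{Macroscopic tunneling in trapped Bose gases: splitting exponents and large deviations}
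\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ trapped bosons in the mean-field and Gross--Pitaevskii limits. The limiting nonlinear functional may have several minimizers exchanged by a symmetry, as happens for attractive bosons in a double well. We prove (i) that the lowest eigenvalues of the many-body Schr\"odinger operator are then split by $e^{-N(S+o(1))}$, where $S$ is the instanton action, an Agmon distance on the Wasserstein space of densities, and (ii) a full large deviation principle for the particle density in the ground state, whose rate function is twice the same distance. No reduction to finitely many modes is made, and neither a small coupling nor non-degenerate minimizers are required.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Large systems of weakly interacting or dilute bosons are governed by a nonlinear one-body theory, that of Hartree or of Gross and Pitaevskii. This has been justified in great detail, see~\cite{LSY,Rougerie}, and so have the corrections due to Bogoliubov~\cite{LNSS,BBCS}. In the mean-field limit one even has expansions to all orders in $N^{-1}$ around a non-degenerate minimizer~\cite{BPS}. This paper is about an effect which is invisible at every order of such expansions: the tunneling of a whole condensate from one minimizer to another.

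The basic example is the symmetric double well
\begin{equation}\label{eq:DW}
\VDW(x)=\min\left(|x-x_L|^s,|x+x_L|^s\right),\qquad s\ge2,\quad x_L=(L/2,0,\dots,0).
\end{equation}
For repulsive interactions it was studied by Rougerie and Spehner~\cite{RS} and by Olgiati, Rougerie and Spehner~\cite{ORS}. They described the competition between the interactions and the tunneling of single particles. In particular, \cite{ORS} obtains the ground state energy up to $o(1)$ from a two-mode Bose--Hubbard model and Bogoliubov corrections, and shows that the populations of the wells fluctuate less than for independent particles.

Attraction makes tunneling collective. The Hartree functional then breaks the reflection symmetry~\cite{AFGST}, a transition which has been observed~\cite{Trenk}, and has minimizing densities $\rho_+$ and $\rho_-$ located in different wells. The many-body ground state remains unique and symmetric. It should therefore be a superposition of two macroscopically distinct condensates~\cite{CLMZ}, separated from the first excited state by a gap which is exponentially small in $N$. The inverse of the gap is the time the gas needs to change wells. In the physics literature such exponents are computed either in a two-mode model or by applying the instanton method~\cite{Coleman} to a formal path integral, see~\cite{Stoof,UL,FA} for the decay of attractive condensates. Neither procedure comes with error bounds on the scale of the quantity being computed.

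Here we determine the exponent for the full $N$-body Schr\"odinger operator. Let $\cE(\rho)$ be the Hartree or Gross--Pitaevskii energy of a probability density $\rho$, and let $e$ be its minimum. We set
\begin{equation}\label{eq:intro d}
\dA(\rho,\rho')=\inf\int\sqrt{\cE(\gamma_t)-e}\;|\dot\gamma_t|\,dt ,
\end{equation}
where the infimum is over curves of densities from $\rho$ to $\rho'$ and $|\dot\gamma_t|$ is the speed in the quadratic Wasserstein metric. When there are two minimizers exchanged by a symmetry, the two lowest eigenvalues satisfy
\begin{equation}\label{eq:intro gap}
\boxed{\;\lim_{N\to\infty}\frac1N\log\big(E_1(N)-E_0(N)\big)=-\dA(\rho_+,\rho_-).\;}
\end{equation}
With more minimizers we obtain the exponents of all the exponentially small gaps. The same distance controls the particle positions in the ground state. If $\cM$ is the set of minimizers, possibly a single point, then
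\begin{equation}\label{eq:intro LDP}
\boxed{\;\bP\Big[\frac1N\sum_{j=1}^N\delta_{x_j}\approx\rho\Big]\approx e^{-2N\dA(\rho,\cM)}\;}
\end{equation}
in the sense of a large deviation principle. This gives the statistics of the population of a well over its whole macroscopic range, for repulsive as well as attractive interactions.

For Schr\"odinger operators in a fixed dimension, the analogue of~\eqref{eq:intro gap} is the theorem of Simon~\cite{Simon} and of Helffer and Sj\"ostrand~\cite{HS}. Mean-field spin systems have a finite-dimensional classical phase space, and large deviations of their ground states were studied in~\cite{IL}. In infinite dimension, Aida~\cite{Aida} bounded the gap of spatially cut-off $P(\phi)_2$ Hamiltonians from above in terms of an Agmon distance. Brooks and Di Ges\`u~\cite{BDG} obtained sharp asymptotics for the stochastic Allen--Cahn equation, whose invariant measure is explicit. In our problem the ground state is not explicit, and the dimension grows with the semiclassical parameter. We are not aware of an earlier determination of the tunneling exponent for a continuum Bose gas.

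Large deviations for Bose gases have been studied for the mean-field dynamics in~\cite{RadSei} and for ground states in~\cite{Rad,NamRad}. These works treat general bounded one-body observables, but only small deviations. The upper and lower bounds of~\cite{RadSei,Rad} agree to second order at the mean, and the existence of a rate function is left open. For observables which are functions of the positions in a trapped ground state, \eqref{eq:intro LDP} gives existence and a formula.

The next section contains the precise statements and an outline of the proof. Our method yields exponents only. It would be interesting to obtain the prefactor in~\eqref{eq:intro gap}, which should involve the determinant of the Bogoliubov fluctuations along the instanton, and to allow hard cores.

\section{Main statements}

\subsection{The many-body Hamiltonian}

On $L^2_{\rm sym}(\R^{dN})$ we consider
\begin{equation}\label{eq:H}
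H_N=\sum_{j=1}^N\big(-\Delta_j+V(x_j)\big)+\frac1{N-1}\sum_{i<j}w(x_i-x_j)+\sum_{i<j}v_N(x_i-x_j),
\end{equation}
with $v_N(x)=N^2v(Nx)$, defined as a quadratic form.

\begin{assumption}[\textbf{The trap}]\label{as:V}\mbox{}\\
$V\ge0$ is continuous, and $C^{-1}|x|^s-C\le V(x)\le C(1+|x|^s)$ for some $s\ge2$.
\end{assumption}

\begin{assumption}[\textbf{The interactions}]\label{as:w}\mbox{}\\
$w$ is real, even, and belongs to $L^p(\R^d)+L^\infty(\R^d)$ for some finite $p>\max(1,d/2)$. If $d=1$, a real multiple of the Dirac mass may be added to it. One of the following holds.
\begin{itemize}
\item \emph{Mean-field case:} $d\ge1$ and $v=0$. We then set $a=0$.
\item \emph{Gross--Pitaevskii case:} $d=3$, and $v\ge0$ is bounded, radial and compactly supported, with scattering length $a$.
\end{itemize}
\end{assumption}

There is no sign or size condition on $w$. Let $E_0(N)<E_1(N)\le\dots$ be the eigenvalues of $H_N$, and $\Psi_0,\Psi_1,\dots$ real orthonormal eigenfunctions. The ground state $\Psi_0>0$ is also the unique ground state on the whole of $L^2(\R^{dN})$. For $X=(x_1,\dots,x_N)$ we write
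\[
\mu_X=\frac1N\sum_{j=1}^N\delta_{x_j},\qquad \bP_N(dX)=\Psi_0(X)^2\,dX .
\]
The limiting energy of a probability measure $\rho$ is
\begin{equation}\label{eq:E}
\cE(\rho)=\int|\nabla\sqrt\rho|^2+\int V\rho+\frac12\iint w(x-y)\rho(x)\rho(y)\,dxdy+4\pi a\int\rho^2
\end{equation}
if $\rho$ is a density with $\sqrt\rho\in H^1\cap L^2(|x|^sdx)$, and $+\infty$ otherwise. We put $e=\min\cE$ and $\cM=\{\cE=e\}$.

\begin{assumption}[\textbf{Symmetry}]\label{as:sym}\mbox{}\\
The isometries of $\R^d$ which preserve $V(x)$ and $w(x-y)$ act transitively on $\cM$.
\end{assumption}

This holds whenever the minimizer is unique, for instance when $\widehat w\ge0$ as in~\cite{ORS}. Theorem~\ref{thm:DW} provides examples with two minimizers.

\subsection{The Agmon distance between densities}

For $r=1,2$, let $\cP_r$ be the set of probability measures on $\R^d$ with a finite $r$-th moment, equipped with the Wasserstein distance $W_r$. A \emph{curve} is an absolutely continuous map $t\mapsto\gamma_t$ from a compact interval to $(\cP_2,W_2)$, and $|\dot\gamma_t|$ is its metric speed. We recall from~\cite[Theorem~8.3.1]{AGS} that $|\dot\gamma_t|$ is the least $L^2(\gamma_t)$-norm of a vector field $b_t$ such that $\partial_t\gamma_t+\operatorname{div}(b_t\gamma_t)=0$.

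\begin{defi}[\textbf{Agmon distance}]\mbox{}\\
Let $g=\sqrt{\cE-e}$. For $\rho,\rho'\in\cP_2$ we define
\[
\dA(\rho,\rho')=\inf\Big\{\int g(\gamma_t)\,|\dot\gamma_t|\,dt\;:\;\gamma\text{ is a curve from }\rho\text{ to }\rho'\Big\},
\]
with the convention $\infty\cdot0=0$. We set $\dA(\rho,\cM)=+\infty$ if $\rho\notin\cP_2$.
\end{defi}

This is the instanton action in geometric form. Indeed, $\int g|\dot\gamma|$ is the infimum of $\int(\frac14|\dot\gamma_t|^2+\cE(\gamma_t)-e)\,dt$ over parametrizations of $\gamma$. Formally, the critical points of the latter are the products $\gamma_t=u_t\widetilde u_t$ which solve the imaginary-time equations
\[
\partial_tu=-(h_\gamma-\mu)u,\qquad\partial_t\widetilde u=(h_\gamma-\mu)\widetilde u,\qquad h_\gamma=-\Delta+V+w*\gamma+8\pi a\gamma .
\]
We shall not use these equations. The description of Schr\"odinger's equation as a mechanical system on Wasserstein space is taken from~\cite{vR}.

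\subsection{Main theorems}

Assumptions~\ref{as:V}--\ref{as:sym} are in force in the first two theorems. Suppose that $\cM=\{\rho_1,\dots,\rho_n\}$ is finite. For $\sigma>0$, let $n(\sigma)$ be the number of connected components of the graph on $\cM$ whose edges are the pairs with $\dA(\rho_i,\rho_j)<\sigma$. Set
\[
S_j=\sup\{\sigma>0:\;n(\sigma)>j\},\qquad1\le j\le n-1 .
\]
Thus $S_1\ge\dots\ge S_{n-1}$ are the edge lengths of a minimal spanning tree of $(\cM,\dA)$. For $n=2$ we simply have $S_1=\dA(\rho_1,\rho_2)$.

\begin{theorem}[\textbf{Tunneling exponents}]\label{thm:gap}\mbox{}\\
Assume that $\cM$ has $n$ elements. For $1\le j\le n-1$ we have $0<S_j<\infty$ and
\begin{equation}\label{eq:gap}
\lim_{N\to\infty}\frac1N\log\big(E_j(N)-E_0(N)\big)=-S_j .
\end{equation}
There is no other exponentially small gap: $E_n(N)-E_0(N)\ge e^{-o(N)}$.

If $\cM=\{\rho_+,\rho_-\}$, the sign of $\Psi_1$ can be chosen so that $\mu_X\to\rho_\pm$ in probability in the states $\Psi^\pm=(\Psi_0\pm\Psi_1)/\sqrt2$.
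\end{theorem}

\begin{theorem}[\textbf{Large deviations in the ground state}]\label{thm:LDP}\mbox{}\\
The function $I=2\dA(\cdot,\cM)$ has compact sublevel sets in $(\cP_1,W_1)$ and vanishes exactly on $\cM$. For every closed set $\mathcal F$ and every open set $\mathcal O$ of $\cP_1$,
\[
\limsup_{N\to\infty}\frac1N\log\bP_N[\mu_X\in\mathcal F]\le-\inf_{\mathcal F}I,\qquad
\liminf_{N\to\infty}\frac1N\log\bP_N[\mu_X\in\mathcal O]\ge-\inf_{\mathcal O}I .
\]
If $\Omega\subset\R^d$ is a Borel set with $|\partial\Omega|=0$, the fraction of particles in $\Omega$ satisfies a large deviation principle with speed $N$ and rate function $y\mapsto\inf\{I(\rho):\rho(\Omega)=y\}$.
\end{theorem}

We make a few remarks on these statements.

\medskip
\noindent\textbf{1.} When $n=2$, let $\Delta_N=E_1(N)-E_0(N)$. Up to a phase,
\[
e^{-itH_N}\Psi^+=\cos(t\Delta_N/2)\,\Psi^++i\sin(t\Delta_N/2)\,\Psi^- .
\]
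The gas thus oscillates coherently between the profiles $\rho_+$ and $\rho_-$, with period $e^{N(S_1+o(1))}$.

\medskip
\noindent\textbf{2.} In the Gross--Pitaevskii case the exponents depend on $v$ only through $a$. The short-range pair correlations therefore remain in equilibrium even during events of exponentially small probability.

\medskip
\noindent\textbf{3.} Without interactions $\Psi_0=u^{\otimes N}$, and comparison with Sanov's theorem gives $I(\rho)=\int\rho\log(\rho/u^2)$. In general $I$ is the substitute for this relative entropy. By Varadhan's lemma, for bounded continuous $\varphi$,
\[
\frac1N\log\big\langle\Psi_0,e^{\sum_j\varphi(x_j)}\Psi_0\big\rangle\longrightarrow\sup_\rho\Big(\int\varphi\,d\rho-I(\rho)\Big).
\]

\medskip
For the double well~\eqref{eq:DW} we can verify the symmetry assumption and evaluate the exponent. As in~\cite{ORS}, the one-particle tunneling parameter is
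\[
T=e^{-2A(L/2)},\qquad A(r)=\frac{r^{1+s/2}}{1+s/2}.
\]

\begin{theorem}[\textbf{Attractive bosons in a double well}]\label{thm:DW}\mbox{}\\
Let $V=\VDW$ and $w=-\lambda w_0$, where $w_0\ge0$ is bounded, radial, compactly supported and not zero almost everywhere. There is $\lambda_0>0$ such that the following holds for fixed $0<\lambda\le\lambda_0$ and $0\le a\le\lambda^2$. For $L$ large enough, $\cM$ consists of exactly two densities $\rho_\pm$, exchanged by the reflection $x^{(1)}\mapsto-x^{(1)}$ of the first coordinate. Moreover
\[
\lim_{L\to\infty}\frac{\dA(\rho_+,\rho_-)}{\log(1/T)}=1 .
\]
\end{theorem}

Hence $E_1(N)-E_0(N)=T^{N(1+o(1))}$ when first $N\to\infty$ and then $L\to\infty$. This agrees with $N$-th order perturbation theory in the hopping term of the two-mode model.

\subsection{Sketch of proof}

We never approximate $\Psi_0$, nor do we use Bogoliubov theory. The only information on $H_N$ that enters is the leading order of the energy, recalled and refined in Section~\ref{sec:energy}, together with the positivity of $e^{-tH_N}$.

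\medskip
\noindent$\bullet$ Section~\ref{sec:prop} bounds matrix elements of $e^{-tH_N}$ from below by an exact inequality, valid in any dimension. It involves the length $D_N$ of curves of \emph{$N$-body probability densities}, measured as in~\eqref{eq:intro d}. Applied to the positive and negative parts of a function, it gives a lower bound on the energy of that function.

\medskip
\noindent$\bullet$ Section~\ref{sec:paths} proves that $\limsup D_N\le\dA$. The main point is that two states of bounded energy per particle with the same macroscopic density are at distance $D_N\to0$, whatever their correlations. We can therefore pass at no cost from an unknown eigenfunction to a trial state. We can also repair the pair correlations of the trial state after transport has distorted them.

\medskip
\noindent$\bullet$ Section~\ref{sec:Agmon} gives the opposite bounds by Agmon's method~\cite{Agmon,Simon,HS}, with weights that depend on $\mu_X$. Since $\cE(\mu_X)=+\infty$, we use approximate distances, as was done in another setting in~\cite{Aida}, and prove that they converge to $\dA$.

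\medskip
Theorems~\ref{thm:gap} and~\ref{thm:LDP} are deduced in Section~\ref{sec:proofs}. Theorem~\ref{thm:DW} concerns only the one-body problem and is proved in Appendix~\ref{app}.

\section{Energy estimates}\label{sec:energy}

\subsection{Notation and elementary bounds}

For a probability density $P$ on $\R^{dN}$ we set
\[
\cE_N(P)=\frac{\langle\sqrt P,H_N\sqrt P\rangle}N,\qquad\cK_N(P)=1+\frac1N\int|\nabla\sqrt P|^2+\frac1N\sum_j\int|x_j|^sP .
\]
We denote by $\cV_N(P)\ge0$ the contribution of $v_N$ to $\cE_N(P)$, and put $\cK=\cK_1$ and
\[
e_N=E_0(N)/N,\qquad q(f)=\langle f,(H_N-E_0(N))f\rangle\ge0 .
\]
Constants may depend on $V,w,v$, but not on $N$. Statements about sequences apply equally to subsequences.

There are even functions $w_k\in C_c^\infty$ and numbers $\eps_k\to0$ such that
\begin{equation}\label{eq:wk}
\pm(w-w_k)(x-y)\le\eps_k\big(2-\Delta_x-\Delta_y+|x|^s+|y|^s\big).
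\end{equation}
For the $L^p$ part of $w$, the Dirac mass, and the restriction of the bounded part to a ball, this follows by mollification and Sobolev's inequality. For the rest one uses $\mathbf 1_{|x-y|>R}\le2(|x|^2+|y|^2)/R^2$. Consequently
\begin{equation}\label{eq:coerc}
C^{-1}\cK_N-C\le\cE_N-\cV_N\le C\cK_N,\qquad C^{-1}\cK(\rho)-C\le\cE(\rho)-4\pi a\int\rho^2\le C\cK(\rho).
\end{equation}
The $w$-term in~\eqref{eq:E} is weakly continuous on sets where $\cK$ is bounded. Hence $\cE$ is weakly lower semicontinuous, and its sublevel sets are compact in $\cP_1$.

Since $W_2(\mu_X,\mu_Y)\le|X-Y|/\sqrt N$, a $W_2$-Lipschitz function $\vartheta$ satisfies
\[
|\nabla_X\vartheta(\mu_X)|\le\Lip(\vartheta)/\sqrt N .
\]
By a \emph{cutoff} we mean $\chi(X)=\cos\vartheta(\mu_X)$, where $\vartheta$ is $W_2$-Lipschitz with values in $[0,\pi/2]$. The IMS formula gives
\begin{equation}\label{eq:IMS}
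q(\chi f)\le q(f)+N^{-1}\Lip(\vartheta)^2\|f\|^2,\qquad q(\zeta\Psi_0)=\int|\nabla\zeta|^2\,d\bP_N ,
\end{equation}
the second identity being valid for any bounded Lipschitz function $\zeta$ on $\R^{dN}$.

Let $G_\delta$ be the centered Gaussian density of covariance $\delta^2$. By convexity, convolution with a probability measure does not increase $\int|\nabla\sqrt P|^2$ or $\int P^2$.

\begin{lemma}[\textbf{Smoothing}]\label{lem:smooth}\mbox{}
\begin{itemize}
\item[(i)] If $\cE(\rho)<\infty$, then $g(\rho*G_\delta)\le C(1+g(\rho))$ for $\delta\le1$, and $\cE(\rho*G_\delta)\to\cE(\rho)$ as $\delta\to0$.
\item[(ii)] For fixed $\delta$ we have $\cE(\mu*G_\delta)\le C_\delta(1+\int|x|^sd\mu)$. The left side is continuous along weakly convergent sequences of measures whose $s$-th moments converge.
\end{itemize}
\end{lemma}

\begin{proof}
The bounds follow from~\eqref{eq:coerc}. The energy is a continuous function of $\sqrt\rho\in H^1\cap L^2(|x|^sdx)$. In both cases the densities converge in $L^1$ and their $s$-th moments converge, so it suffices to prove that the kinetic energies converge. In (i) this follows from convexity and lower semicontinuity. In (ii) we use
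\[
|\nabla(\mu*G_\delta)|^2/(\mu*G_\delta)\le\mu*\big(|\nabla G_\delta|^2/G_\delta\big).
\]
The left side converges pointwise and the right side converges in $L^1$, so dominated convergence applies.
\end{proof}

\subsection{Lower bound}

\begin{proposition}[\textbf{Energy lower bound}]\label{pro:liminf}\mbox{}
\begin{itemize}
\item[(i)] Let $P_N$ be symmetric with $\sup\cE_N(P_N)<\infty$. The laws of $\mu_X$ under $P_N$ are tight on $\cP_1$. If they converge to $Q$, then $\liminf\cE_N(P_N)\ge\int\cE\,dQ$.
\item[(ii)] If $\cE(\rho_k)\to e$, a subsequence of $(\rho_k)$ converges in $W_2$ to a point of $\cM$. In particular, $\cM$ is $W_2$-compact.
\item[(iii)] If $P_N$ is symmetric and $\cE_N(P_N)\to e$, then $\int W_2(\mu_X,\cM)^2\,dP_N\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Tightness follows from~\eqref{eq:coerc}, because the sets $\{\int|x|^2d\mu\le M\}$ are compact in $\cP_1$. Suppose first that $w=0$, so that $\cE$ is convex. For $\varphi$ bounded and Lipschitz, let
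\[
\ell_\varphi(\mu)=\inf_\rho\Big(\cE(\rho)+\int\varphi\,d\rho\Big)-\int\varphi\,d\mu .
\]
By the Fenchel--Moreau theorem $\cE=\sup_\varphi\ell_\varphi$, and by separability a sequence $\varphi_1,\varphi_2,\dots$ suffices.

We use the theorem of Lieb, Seiringer and Yngvason~\cite{LSY}: if $w=0$, $v$ is as in Assumption~\ref{as:w}, and the external potential is locally bounded and tends to $+\infty$ at infinity, then $E_0(N)/N$ converges to the minimum of~\eqref{eq:E}. For $v=0$ this is trivial. Applied to $V+\varphi$, it says that $N^{-1}H_N\ge\ell_\varphi(\mu_X)-o(1)$ as quadratic forms.

Fix $m$ and $\eps>0$. Choose Lipschitz functions $\eta_1,\dots,\eta_m$ on $\R^m$ such that $\sum\eta_i^2=1$ and $y_i\ge\max_jy_j-\eps$ on the support of $\eta_i$. The IMS formula for the partition $\eta_i(\ell_{\varphi_1}(\mu_X),\dots,\ell_{\varphi_m}(\mu_X))$ gives
\[
N^{-1}H_N\ge\max_{i\le m}\ell_{\varphi_i}(\mu_X)-\eps-o(1).
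\]
The claim follows by letting $N\to\infty$, then $\eps\to0$ and $m\to\infty$.

For general $w$, the energy per particle due to $w_k$ is $\frac12\iint w_k\,d\mu_Xd\mu_X+O(N^{-1})$, and the main term is a bounded continuous function of $\mu_X$. By~\eqref{eq:wk}, replacing $w$ by $w_k$ changes the two sides by at most $\eps_k\cK_N(P_N)$ and $\eps_k\int\cK\,dQ$. The last integral is finite by the case $w=0$. This proves (i).

(ii) A subsequence converges weakly to some $\rho\in\cM$. Write $\cE$ as the sum of $\frac12\int V\rho$ and of the energy with trap $V/2$. Both terms are lower semicontinuous and their sum converges, so $\int V\rho_k\to\int V\rho$. Hence $|x|^2$ is uniformly integrable, and the convergence holds in $W_2$.

(iii) We may assume that the laws converge to $Q$. By (i), $Q$ is concentrated on $\cM$. The same splitting, with (i) applied to $V/2$, shows that $|x|^2$ is uniformly integrable for the one-particle marginals of $P_N$. By (ii) it is also uniformly integrable over $\cM$. We conclude with the inequality
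\[
W_2(\mu,\rho)^2\le2R\,W_1(\mu,\rho)+4\int_{|x|>R}|x|^2\,d(\mu+\rho).\qedhere
\]
\end{proof}

\subsection{Trial states with distorted correlations}

\begin{defi}[\textbf{Profile}]\mbox{}\\
A sequence of symmetric probability densities $P_N$ has \emph{profile} $\rho$ if $\sup\cE_N(P_N)<\infty$ and $\int W_2(\mu_X,\rho)^2\,dP_N\to0$.
\end{defi}

A profile has finite energy, by Proposition~\ref{pro:liminf}. In the Gross--Pitaevskii case, let $f$ solve $-\Delta f+\frac12vf=0$ with $f\to1$ at infinity. This function is $C^1$, radial, positive and nondecreasing. It equals $1-a/|x|$ outside the range of $v$, and
\[
\int\Big(|\nabla f|^2+\frac12vf^2\Big)=4\pi a .
\]
Put $f_N(x)=\min\{1,f(Nx)/f(\sqrt N)\}$. In the mean-field case put $f_N=1$. Given a density $\rho$ and a map $\Theta:\R^d\to\R^d$, we define the Jastrow-type probability density
\[
J_N^{\rho,\Theta}(X)=\frac1{Z_N}\prod_j\rho(x_j)\prod_{i<j}\ff(x_i,x_j)^2,\qquad\ff(x,y)=f_N(\Theta x-\Theta y).
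\]

\begin{proposition}[\textbf{Energy upper bound}]\label{pro:trial}\mbox{}\\
There is a function $\omega$ with $\omega(\tau)\to\omega(0)=0$ as $\tau\to0$ such that the following holds. Let $\|\rho\|_\infty\le K$, $\cE(\rho)\le K$ and $\Lip(\Theta-{\rm id})\le\tau\le1/2$. Then $J_N^{\rho,\Theta}$ has profile $\rho$, its one-particle marginal is at most $(1+o(1))\rho$, and
\[
\cE_N(J_N^{\rho,\Theta})\le\cE(\rho)+K\omega(\tau)+o(1).
\]
For given $K$, the terms $o(1)$ are uniform in $\rho$ and $\Theta$.
\end{proposition}

\begin{proof}
In the mean-field case $\cE_N(\rho^{\otimes N})=\cE(\rho)$, and the statement is the law of large numbers. In the other case, $1-f\le C/|x|$ and $|\nabla f|\le C/(1+|x|^2)$. Since $\Theta$ is bi-Lipschitz and $f_N=1$ for $|x|\ge N^{-1/2}$,
\begin{equation}\label{eq:fbounds}
\sup_x\int(1-\ff^2)\,dy\le CN^{-2},\qquad\sup_x\int|\nabla_x\ff|\,dy\le CN^{-3/2}.
\end{equation}
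Let $Z_m$ be the normalization for $m\le N$ particles, with the same $\ff$. From the inequality $\prod_j\ff_j^2\ge1-\sum_j(1-\ff_j^2)$ we get $Z_{m+1}\ge(1-CK/N)Z_m$. Therefore the $k$-particle marginals, $k\le3$, satisfy
\begin{equation}\label{eq:marg}
J^{(k)}\le(1+o(1))\prod_{j\le k}\rho(x_j)\prod_{i<j\le k}\ff(x_i,x_j)^2\le(1+o(1))\rho^{\otimes k}.
\end{equation}
In particular $J^{(2)}-\rho^{\otimes2}\to0$ in $L^1$ and $|x|^2$ is uniformly integrable for $J^{(1)}$, which gives $\int W_2(\mu_X,\rho)^2dJ\to0$. As $w(x-y)$ is bounded in $L^p(\rho^{\otimes2})$, H\"older's inequality shows that the $w$-term converges to that of $\cE(\rho)$. The $V$-term is at most $(1+o(1))\int V\rho$.

With $u=\sqrt\rho$, the kinetic energy per particle is
\[
\int\Big|\nabla\log u(x_1)+\sum_{j\ge2}\nabla_{x_1}\log\ff(x_1,x_j)\Big|^2dJ .
\]
We expand the square and use~\eqref{eq:marg}. By~\eqref{eq:fbounds}, the terms which mix $u$ and $\ff$ are $O(N^{-1/2})$, and those with two different indices $j$ are $O(N^{-1})$. The remaining terms, together with $\cV_N$, are bounded by $1+o(1)$ times
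\[
\int|\nabla u|^2+N\iint\Big(|\nabla_x\ff|^2+\frac12v_N(x-y)\ff^2\Big)\rho(x)\rho(y)\,dxdy .
\]
Since $|\Theta x-\Theta y|$ lies between $(1-\tau)|x-y|$ and $(1+\tau)|x-y|$, the bracket is at most $(1+o(1))N^2k_\tau(N|x-y|)$, where
\[
k_\tau(r)=(1+\tau)^2\sup_{|r'-r|\le\tau r}|f'(r')|^2+\frac12v(r)f((1+\tau)r)^2 .
\]
By dominated convergence, $\omega(\tau)=\int_{\R^3}k_\tau-4\pi a$ tends to zero with $\tau$. Young's inequality and $\int\rho^2\le K$ conclude the proof.
\end{proof}

Apply this to $\rho*G_\delta$ with $\Theta={\rm id}$, and let $\delta\to0$ slowly. By Lemma~\ref{lem:smooth}, every $\rho$ of finite energy is the profile of a sequence with $\limsup\cE_N(P_N)\le\cE(\rho)$. Together with Proposition~\ref{pro:liminf}, this gives $e_N\to e$.

\section{A lower bound on the imaginary-time propagator}\label{sec:prop}

\begin{defi}[\textbf{Many-body Agmon distance}]\mbox{}\\
For probability densities $P,P'$ on $\R^{dN}$ with finite second moments, let
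\[
D_N(P,P')=\inf\int\Big(\cE_N(P_t)-e_N+\frac1N\Big)^{1/2}\,\frac{|\dot P_t|}{\sqrt N}\,dt .
\]
The infimum is over absolutely continuous curves from $P$ to $P'$ in the quadratic Wasserstein space of $\R^{dN}$.
\end{defi}

Clearly $D_N$ obeys the triangle inequality. The next bound is a one-sided form of the variational principle behind stochastic mechanics and Schr\"odinger bridges, see~\cite{GM,CGP}. We give a direct proof.

\begin{proposition}[\textbf{Propagator bound}]\label{pro:prop}
\[
\sup_{t>0}\big\langle\sqrt{P'},e^{-t(H_N-E_0(N)+1)}\sqrt P\big\rangle\ge e^{-ND_N(P,P')}.
\]
\end{proposition}

\begin{proof}
Here $N$ is fixed. For $H=-\Delta+U$ on $\R^{dN}$ and a curve $(P_t)_{0\le t\le t_*}$ we claim that
\begin{equation}\label{eq:action}
\big\langle\sqrt{P_{t_*}},e^{-t_*H}\sqrt{P_0}\big\rangle\ge e^{-\mathcal A},\qquad\mathcal A=\int_0^{t_*}\Big(\frac14|\dot P_t|^2+\big\langle\sqrt{P_t},H\sqrt{P_t}\big\rangle\Big)dt .
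\end{equation}
We may assume that $\mathcal A<\infty$.

\medskip
\noindent\textbf{Step 1: smooth potentials.} Let $U$ be bounded with bounded derivatives. Let $b_t$ be the velocity field of minimal norm, and $z_t=\nabla\log\sqrt{P_t}$. We use the chain rule for the entropy $\Ent(P)=\int P\log P$, see~\cite[Corollary~2.4.10, Section~10.1.2 and Theorem~10.4.6]{AGS}. It states that if $\int\|b_t\|_{L^2(P_t)}\|z_t\|_{L^2(P_t)}dt<\infty$, then $\Ent(P_t)$ is finite and absolutely continuous, and
\begin{equation}\label{eq:chain}
\frac d{dt}\Ent(P_t)=2\int b_t\cdot z_t\,dP_t .
\end{equation}
The hypothesis holds because $\mathcal A<\infty$.

Let $\psi_0$ be smooth, bounded with bounded derivatives, and bounded below by a positive constant. Then $\theta_t=\log(e^{-tH}\psi_0)$ is smooth and bounded with bounded derivatives, and $\partial_t\theta=\Delta\theta+|\nabla\theta|^2-U$. The continuity equation and an integration by parts give
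\begin{align*}
\frac d{dt}\Big(\frac12\Ent(P_t)-\int\theta_t\,dP_t\Big)
&=\int\Big(b\cdot(z-\nabla\theta)+2z\cdot\nabla\theta-|\nabla\theta|^2+U\Big)dP_t\\
&=\int\Big(b\cdot(z-\nabla\theta)-|z-\nabla\theta|^2+|z|^2+U\Big)dP_t\\
&\le\frac14|\dot P_t|^2+\big\langle\sqrt{P_t},H\sqrt{P_t}\big\rangle .
\end{align*}
Hence
\[
\int\log\frac{e^{-t_*H}\psi_0}{\sqrt{P_{t_*}}}\,dP_{t_*}\ge\int\log\frac{\psi_0}{\sqrt{P_0}}\,dP_0-\mathcal A .
\]
By bounded approximation almost everywhere, this remains true for $\psi_0=\min(\sqrt{P_0},M)+\eps$. Let $\eps\downarrow0$ by monotone convergence. By Jensen's inequality the left side is then at most $\log\langle\sqrt{P_{t_*}},e^{-t_*H}\sqrt{P_0}\rangle$. As $M\uparrow\infty$, the integral on the right tends to zero. This proves~\eqref{eq:action}.

\medskip
\noindent\textbf{Step 2: general potentials.} A continuous potential which is bounded below is an increasing limit of potentials as in Step~1. The semigroups converge strongly and the actions are at most $\mathcal A$, so~\eqref{eq:action} holds for such potentials. Next, replace $w$ and $v_N$ in $H_N$ by smooth approximations as in~\eqref{eq:wk}. The quadratic form changes by at most $\eps(H_N+C_N)$, with $\eps$ arbitrarily small. Both the semigroup and the action thus converge, and~\eqref{eq:action} holds for $H=H_N-E_0(N)+1$.

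\medskip
\noindent\textbf{Step 3: choice of the time.} The case $P=P'$ follows by letting $t\to0$. Otherwise take a curve from $P$ to $P'$, parametrized by arclength $r$, for which $\Gamma(r)=(q(\sqrt{P_r})+1)^{1/2}$ is integrable. Reparametrize it by $dt=dr/(2\Gamma(r))$. The speed becomes $2\Gamma$, and $\mathcal A=\int2\Gamma^2dt=\int\Gamma\,dr$. The infimum of the last integral is $ND_N(P,P')$.
\end{proof}

For a nonzero function $\varphi\ge0$, write $P_\varphi=\varphi^2/\|\varphi\|^2$. For real $F$, write $F_\pm=\max(\pm F,0)$.

\begin{corollary}[\textbf{Overlaps and sign changes}]\label{cor:two}\mbox{}\\
Let $\varphi,\varphi'\ge0$ be nonzero elements of the form domain.
\begin{itemize}
\item[(i)] If $\varphi\le\Psi_0$, then $\langle\Psi_0,\varphi'\rangle\ge\|\varphi\|\,\|\varphi'\|\,e^{-ND_N(P_\varphi,P_{\varphi'})}$.
\item[(ii)] If $F$ is real, $\varphi\le F_+$ and $\varphi'\le F_-$, then $q(F)\ge4\|\varphi\|\,\|\varphi'\|\,e^{-ND_N(P_\varphi,P_{\varphi'})}$.
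\end{itemize}
\end{corollary}

\begin{proof}
The contraction $R_t=e^{-t(H_N-E_0(N))}$ preserves positivity and fixes $\Psi_0$. So $\langle\Psi_0,\varphi'\rangle=\langle\Psi_0,R_t\varphi'\rangle\ge\langle\varphi,R_t\varphi'\rangle$, and (i) follows from Proposition~\ref{pro:prop}. For (ii),
\[
4\langle\varphi,R_t\varphi'\rangle\le4\langle F_+,R_tF_-\rangle=\langle|F|,R_t|F|\rangle-\langle F,R_tF\rangle\le\langle F,(1-R_t)F\rangle\le t\,q(F).
\]
Multiply by $e^{-t}$, use $te^{-t}\le1$, and apply Proposition~\ref{pro:prop}.
\end{proof}

\section{Paths between many-body states}\label{sec:paths}

The aim of this section is the following.

\begin{proposition}[\textbf{From one-body to many-body paths}]\label{pro:limsup}\mbox{}\\
If $P_N$ has profile $\rho$ and $P_N'$ has profile $\rho'$, then
\[
\limsup_{N\to\infty}D_N(P_N,P'_N)\le\dA(\rho,\rho').
\]
\end{proposition}

We start with a bound which is uniform in $N$ and requires no knowledge of the correlations.

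\begin{lemma}[\textbf{States with close densities}]\label{lem:close}\mbox{}\\
Let $P,P'$ be symmetric with $\cE_N(P),\cE_N(P')\le K$, and let
\[
\eta^2=\iint W_2(\mu_X,\mu_Y)^2\,dP(X)\,dP'(Y).
\]
Then $D_N(P,P')\le C_K(\eta^{1/4}+\eta)$. Likewise, if $\cE(\rho),\cE(\rho')\le K$ and $\eta=W_2(\rho,\rho')$, then $\dA(\rho,\rho')\le C_K(\eta^{1/4}+\eta)$.
\end{lemma}

\begin{proof}
Draw $X$ and $Y$ independently from $P$ and $P'$. Relabel $Y$ so that $|X-Y|^2=NW_2(\mu_X,\mu_Y)^2$, and then apply one uniform random permutation to both. By symmetry the resulting pair $(X,Y)$ still has marginals $P,P'$, and $\bE|X-Y|^2=N\eta^2$. Let $\xi$ be an independent standard Gaussian vector, and let $\delta\le1$. We follow the laws of
\[
X+\sigma\xi\quad(\sigma:0\to\delta),\qquad(1-t)X+tY+\delta\xi\quad(t:0\to1),\qquad Y+\sigma\xi\quad(\sigma:\delta\to0).
\]
The $s$-th moments per particle stay bounded by $C_K$.

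On the first leg the speed is at most $\sqrt{dN}$ and the kinetic energy is at most that of $P$. In the Gross--Pitaevskii case, $\cV_N$ is the energy of $P$ for the pair potential $v_N*G_{\sqrt2\sigma}$. We have
\[
\|v_N*G_{\sqrt2\sigma}\|_{L^{3/2}}\le\|v_N\|_{L^1}\|G_{\sqrt2\sigma}\|_{L^{3/2}}\le\frac C{N\sigma},
\]
so Sobolev's inequality gives $\cV_N\le C\cK_N(P)/\sigma$. By~\eqref{eq:coerc} the first leg costs at most $C_K\int_0^\delta\sigma^{-1/2}d\sigma\le C_K\delta^{1/2}$. The same holds for the third leg.

On the second leg the speed is at most $\sqrt N\eta$. The law is a convolution with a Gaussian, so the kinetic energy per particle is at most $C\delta^{-2}$, and
\[
\cV_N\le N\|v_N\|_{L^1}\|G_{\sqrt2\delta}\|_{L^\infty}\le C\delta^{-3}.
\]
This leg costs at most $C_K\delta^{-3/2}\eta$. We choose $\delta=\min(1,\eta^{1/2})$.

For $\dA$ we use the same path in $\R^d$, with $(X,Y)$ an optimal coupling of $\rho$ and $\rho'$. The term $4\pi a\int\rho^2$ is at most $C_K$ on the outer legs and at most $C\delta^{-3}$ on the middle one.
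\end{proof}

With Proposition~\ref{pro:liminf}(ii) we obtain
\begin{equation}\label{eq:near}
g(\rho_k)\to0\quad\Longrightarrow\quad\dA(\rho_k,\cM)\to0 .
\end{equation}

\begin{lemma}[\textbf{Regular curves}]\label{lem:reg}\mbox{}\\
Let $\rho\ne\rho'$ have finite energy and let $\eps>0$. There is a curve $(\nu_t)_{0\le t\le\ell}$ solving $\partial_t\nu_t+\operatorname{div}(b_t\nu_t)=0$ such that:
\begin{itemize}
\item[(i)] $\|\nu_t\|_\infty$, $\cE(\nu_t)$, $\|b_t\|_\infty$ and $\Lip(b_t)$ are bounded uniformly in $t$, and $\|b_t\|_{L^2(\nu_t)}\le1$;
\item[(ii)] $W_2(\nu_0,\rho)\le\eps$ and $\cE(\nu_0)\le\cE(\rho)+1$, and likewise for $\nu_\ell$ and $\rho'$;
\item[(iii)] $\int_0^\ell g(\nu_t)\,dt\le\dA(\rho,\rho')+\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:close}, $\dA(\rho,\rho')$ is finite. Take a curve $(\gamma_t)_{0\le t\le\ell}$, parametrized by arclength, with $\int g(\gamma_t)dt<\dA(\rho,\rho')+\eps$. By Lemma~\ref{lem:smooth}(i) and dominated convergence, $\gamma_t*G_\delta$ satisfies (ii) and (iii) with strict inequalities when $\delta$ is small. Fix such a $\delta$.

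Let $\gamma^R_t$ be the image of $\gamma_t$ under the projection onto the closed ball $B_R$. This curve is $1$-Lipschitz. By Lemma~\ref{lem:smooth}(ii) and dominated convergence, $\gamma^R_t*G_\delta$ satisfies the same strict inequalities when $R$ is large. The function $\mu\mapsto g(\mu*G_\delta)$ is uniformly continuous on the probability measures on $B_R$. We may therefore replace $\gamma^R$ by its piecewise geodesic interpolation on a fine grid.

On each interval of the grid this interpolation is the law of a random point $X_t\in B_R$, affine in $t$, whose velocity $\dot X$ is bounded and satisfies $\bE|\dot X|^2\le1$. Let $\nu_t$ be the law of $X_t+\delta\xi$, and set
\[
b_t(x)=\bE\big[\dot X\,\big|\,X_t+\delta\xi=x\big].
\]
The continuity equation holds, and $\|b_t\|_{L^2(\nu_t)}\le1$ by Jensen's inequality. The derivative of $b_t$ is $\delta^{-2}$ times the conditional covariance of $\dot X$ and $X_t$, hence it is bounded. The other bounds in (i) are clear.
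\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:limsup}]
Lemma~\ref{lem:close} shows that $D_N\to0$ for two sequences with the same profile. So let $\rho\ne\rho'$, and take $\nu_t,b_t$ from Lemma~\ref{lem:reg}. Let $K$ bound $\|\nu_t\|_\infty$ and $\cE(\nu_t)$, and let $\tau\in(0,1/2]$.

Choose $0=t_0<\dots<t_m=\ell$ so that, for $t\in[t_i,t_{i+1}]$, the flow $\Theta_{i,t}$ of $b$ from time $t$ back to time $t_i$ satisfies $\Lip(\Theta_{i,t}-{\rm id})\le\tau$. Since $b$ is Lipschitz, $\nu_t$ is transported by its flow. Consequently the curve
\[
t\mapsto J_N^{\nu_t,\Theta_{i,t}},\qquad t_i\le t\le t_{i+1},
\]
is obtained from $J_N^{\nu_{t_i},{\rm id}}$ by moving every particle with velocity $b_t$. By the bound on the marginal in Proposition~\ref{pro:trial}, its speed is at most $(1+o(1))\sqrt N$. By the energy bound there and $e_N\to e$, its length for $D_N$ is at most
\[
\int_{t_i}^{t_{i+1}}\big(g(\nu_t)^2+K\omega(\tau)\big)^{1/2}dt+o(1).
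\]
The end of one piece and the beginning of the next have the same profile, so joining them costs $o(1)$. Using (iii),
\[
\limsup_{N\to\infty}D_N\big(J_N^{\nu_0,{\rm id}},J_N^{\nu_\ell,{\rm id}}\big)\le\dA(\rho,\rho')+\eps+\ell\sqrt{K\omega(\tau)},
\]
and we let $\tau\to0$. Finally, by (ii) and Lemma~\ref{lem:close},
\[
\limsup_{N\to\infty}\Big(D_N(P_N,J_N^{\nu_0,{\rm id}})+D_N(P'_N,J_N^{\nu_\ell,{\rm id}})\Big)\le C(\eps^{1/4}+\eps).
\]
The constant depends only on the energies of $P_N,P_N',\rho,\rho'$, and not on $\eps$. Letting $\eps\to0$ concludes the proof.
\end{proof}

\section{Agmon estimates}\label{sec:Agmon}

For $k\ge1$ we define $g_k\ge0$ on $\cP_1$ by
\[
g_k(\mu)^2=\min\Big\{k,\;\inf_\rho\big(g(\rho)^2+kW_1(\rho,\mu)\big)\Big\}.
\]
This function is bounded and continuous, and $g_k\le g$. Because the sublevel sets of $g$ are compact,
\begin{equation}\label{eq:gk}
\begin{gathered}
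\sup_kg_k(\mu_k)<\infty\quad\Longrightarrow\quad(\mu_k)\text{ is precompact in }\cP_1,\\
\mu_k\to\mu\text{ in }\cP_1\quad\Longrightarrow\quad\liminf_kg_k(\mu_k)\ge g(\mu).
\end{gathered}
\end{equation}
Let $\dA_k\le\dA$ be defined like $\dA$, with $g_k$ in place of $g$. Testing with a geodesic, we see that
\begin{equation}\label{eq:slope}
\dA_k\le\sqrt k\,W_2,\qquad\limsup_{W_2(\mu',\mu)\to0}\frac{\dA_k(\mu,\mu')}{W_2(\mu,\mu')}\le g_k(\mu).
\end{equation}

\begin{lemma}[\textbf{Convergence of the approximate distances}]\label{lem:dk}\mbox{}
\begin{itemize}
\item[(i)] If $\mu_k\in\cP_2$ and $\liminf\dA_k(\mu_k,\cM)\le S<\infty$, a subsequence of $(\mu_k)$ converges in $\cP_1$ to some $\mu$ with $\dA(\mu,\cM)\le S$.
\item[(ii)] If $\cM$ is finite and is the disjoint union of nonempty sets $\cC$ and $\cC'$, then $\dA_k(\cC,\cC')\to\dA(\cC,\cC')$.
\end{itemize}
\end{lemma}

\begin{proof}
We first record a compactness property. Let $\gamma^k:[0,\ell]\to\cP_2$ be $1$-Lipschitz, with $\int g_k(\gamma^k_t)dt$ bounded. There are times $t_k$ at which $g_k(\gamma^k_{t_k})$ is bounded, so by~\eqref{eq:gk} a subsequence of $\gamma^k_{t_k}$ converges in $\cP_1$ to a measure of finite energy. All the $\gamma_t^k$ lie within $W_2$-distance $\ell$ of this subsequence. Their first moments are thus uniformly integrable, and they form a precompact subset of $\cP_1$. By the Arzel\`a--Ascoli theorem, a further subsequence converges uniformly in $\cP_1$. The limit $\gamma$ is a $1$-Lipschitz curve in $\cP_2$, since $W_2$ is lower semicontinuous. By~\eqref{eq:gk} and Fatou's lemma,
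\[
\int_0^\ell g(\gamma_t)\,dt\le\liminf_k\int_0^\ell g_k(\gamma^k_t)\,dt .
\]

(i) Take almost optimal curves from $\mu_k$ to $\cM$, parametrized by arclength, and extend them by constants to $[0,\infty)$. Since $g_k=0$ on $\cM$, we have $\int_0^\infty g_k(\gamma^k_t)dt\le S+o(1)$ along a subsequence. A diagonal argument yields a $1$-Lipschitz limit $\gamma$ with $\int_0^\infty g(\gamma_t)dt\le S$. There are then times $t_j\to\infty$ with $g(\gamma_{t_j})\to0$. By~\eqref{eq:near}, $\mu=\gamma_0$ satisfies $\dA(\mu,\cM)\le S$.

(ii) Let $S>\liminf\dA_k(\cC,\cC')$. Along a subsequence, take curves from $\cC$ to $\cC'$, parametrized by arclength and extended by constants to $\R$, with $\int_\R g_k(\gamma_t^k)dt\le S$. Fix $\ell$. In each interval $[j\ell,(j+1)\ell]$ pick a point of the curve at which $g_k\le S/\ell$, and record whether it is closer in $W_1$ to $\cC$ than to $\cC'$. The answer is yes for $j\to-\infty$ and no for $j\to+\infty$, so it changes between two consecutive intervals.

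We apply the compactness property to the piece of length $2\ell$ over these two intervals. This gives $\nu_\ell,\nu'_\ell$ such that $\dA(\nu_\ell,\nu'_\ell)\le S$ and $g(\nu_\ell),g(\nu'_\ell)\le S/\ell$, with
\[
W_1(\nu_\ell,\cC)\le W_1(\nu_\ell,\cC'),\qquad W_1(\nu'_\ell,\cC')\le W_1(\nu'_\ell,\cC).
\]
Let $\ell\to\infty$. By Proposition~\ref{pro:liminf}(ii), subsequences of $\nu_\ell$ and $\nu'_\ell$ converge in $W_2$ to points of $\cC$ and $\cC'$ respectively. Lemma~\ref{lem:close} now gives $\dA(\cC,\cC')\le S$.
\end{proof}

\begin{proposition}[\textbf{Decay of the ground state}]\label{pro:Agmon}\mbox{}\\
For every $k$ and $\Lambda>0$,
\[
\limsup_{N\to\infty}\frac1N\log\bP_N\big[\dA_k(\mu_X,\cM)\ge\Lambda\big]\le-2\Lambda .
\]
\end{proposition}

\begin{proof}
Let $F(X)=\min\{\dA_k(\mu_X,\cM),\Lambda\}$ and $0<\theta<1$. Consider the probability density
\[
P_N=Z^{-1}e^{2\theta NF}\Psi_0^2,\qquad Z=\int e^{2\theta NF}d\bP_N .
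\]
By~\eqref{eq:slope}, $N|\nabla F|^2\le g_k(\mu_X)^2$ almost everywhere. Hence~\eqref{eq:IMS} gives
\begin{equation}\label{eq:tilt}
\cE_N(P_N)-e_N=\theta^2N\int|\nabla F|^2dP_N\le\theta^2\int g_k(\mu_X)^2\,dP_N\le k .
\end{equation}
If $Q$ is a limit point of the laws of $\mu_X$ under $P_N$, Proposition~\ref{pro:liminf}(i) implies
\[
\int g^2\,dQ\le\theta^2\int g_k^2\,dQ\le\theta^2\int g^2\,dQ .
\]
The middle term is finite, so all three vanish. By~\eqref{eq:tilt}, $\cE_N(P_N)\to e$. Proposition~\ref{pro:liminf}(iii) and~\eqref{eq:slope} then give $\int F\,dP_N\to0$. By Jensen's inequality,
\[
Z^{-1}=\int e^{-2\theta NF}dP_N\ge e^{-o(N)}.
\]
Markov's inequality gives the bound $-2\theta\Lambda$, and we let $\theta\to1$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We first note that $\dA(\rho,\rho')>0$ if $\rho\notin\cM$ and $\rho'\ne\rho$. Indeed, by lower semicontinuity $g$ is bounded below by a positive constant near $\rho$. Similarly, if $\cM$ is finite, $g$ is bounded below on small $W_2$-annuli around its points, by Proposition~\ref{pro:liminf}(ii). Distinct minimizers are thus at positive distance, and this distance is finite by Lemma~\ref{lem:close}.

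Next, $\bP_N$ is invariant under the symmetries, and $W_2(\mu_X,\cM)\to0$ in $\bP_N$-probability by Proposition~\ref{pro:liminf}(iii). Cover the compact set $\cM$ by finitely many balls of radius $r/2$ centered in $\cM$. By Assumption~\ref{as:sym}, balls of radius $r$ centered in $\cM$ all have the same probability. Hence
\begin{equation}\label{eq:mass}
\liminf_{N\to\infty}\bP_N\big[W_2(\mu_X,\rho_*)<r\big]>0\qquad\text{for all }\rho_*\in\cM\text{ and }r>0 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:LDP}}

The sublevel sets of $I$ are compact by Lemma~\ref{lem:dk}(i), since $\dA_k\le\dA$. We have just seen that $I>0$ outside $\cM$.

\medskip
\noindent\textbf{Upper bound.} Let $\mathcal F$ be closed and $0<\Lambda<\inf_{\mathcal F}\dA(\cdot,\cM)$. By Lemma~\ref{lem:dk}(i), there is $k$ such that $\dA_k(\cdot,\cM)\ge\Lambda$ on $\mathcal F\cap\cP_2$. Proposition~\ref{pro:Agmon} gives the claim.

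\medskip
\noindent\textbf{Lower bound.} Let $\mathcal O$ be open, let $\rho\in\mathcal O$ satisfy $I(\rho)<\infty$, and let $\eps>0$. Almost every point of an almost optimal curve from $\cM$ to $\rho$ has finite energy. So there are $\rho_*\in\cM$ and $\rho'\in\mathcal O$ of finite energy such that $\dA(\rho_*,\rho')\le\dA(\rho,\cM)+\eps$.

Take a sequence $P'_N$ with profile $\rho'$. Let $\chi'$ be a cutoff equal to $1$ near $\rho'$ and vanishing outside $\mathcal O$, and put $\varphi'_N=\chi'\sqrt{P'_N}$. Then $\|\varphi_N'\|\to1$, and by~\eqref{eq:IMS} the sequence $P_{\varphi'_N}$ has profile $\rho'$.

Let $\chi_N$ be a cutoff equal to $1$ on the $W_2$-ball of radius $r_N$ around $\rho_*$ and vanishing outside the ball of radius $2r_N$, with $\Lip(\vartheta)\le C/r_N$. Put $\varphi_N=\chi_N\Psi_0$. By~\eqref{eq:mass} we can let $r_N\to0$ so slowly that $r_N\ge N^{-1/2}$ and $\|\varphi_N\|^2\ge1/N$ for large $N$. Then $q(\varphi_N)\le C$ by~\eqref{eq:IMS}, so $\cE_N(P_{\varphi_N})\le e_N+C$. Hence $P_{\varphi_N}$ has profile $\rho_*$.

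The Cauchy--Schwarz inequality, Corollary~\ref{cor:two}(i) and Proposition~\ref{pro:limsup} now give
\[
\bP_N[\mu_X\in\mathcal O]\ge\frac{\langle\Psi_0,\varphi'_N\rangle^2}{\|\varphi_N'\|^2}\ge\frac1N\,e^{-2N(\dA(\rho_*,\rho')+o(1))},
\]
which is the lower bound.

\medskip
\noindent\textbf{Number of particles in a set.} If $I(\rho)<\infty$, then $\rho$ is the endpoint of a curve along which $\int(1+g(\gamma_t))|\dot\gamma_t|\,dt<\infty$. By~\eqref{eq:coerc} the chain rule~\eqref{eq:chain} applies, so $\rho$ has finite entropy and is absolutely continuous. The map $\mu\mapsto\mu(\Omega)$ is therefore continuous at every point where $I$ is finite. This suffices for the contraction principle~\cite[Theorem~4.2.1 and the remarks after it]{DZ}.\qed

\subsection{Proof of Theorem~\ref{thm:gap}}

We have seen that $0<S_j<\infty$. Let $5r$ be smaller than the mutual $W_2$-distances of the minimizers. Let $\chi_i$ be cutoffs, given by one function of $W_2(\mu_X,\rho_i)$, equal to $1$ on the ball of radius $r$ and vanishing outside the ball of radius $2r$. The functions $\chi_i\Psi_0$ have disjoint supports, and $\|\chi_i\Psi_0\|^2\to1/n$ by symmetry.

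\medskip
\noindent\textbf{Step 1: upper bound on the gaps.} Suppose that $n(\sigma)>j\ge1$. Let $\cC$ be a component of the graph, let $\cC'=\cM\setminus\cC$, and let $0<\eps<\sigma/2$. We have $\dA(\cC,\cC')\ge\sigma$. By Lemma~\ref{lem:dk}(ii) we can fix $k$ such that $\dA_k(\cC,\cC')\ge\sigma-\eps$ for all components. Set
\[
\zeta_\cC(X)=\min\Big\{1,\;\eps^{-1}\big(\dA_k(\mu_X,\cC')-\dA_k(\mu_X,\cC)\big)_+\Big\}.
\]
This function equals $1$ when $\mu_X$ is near $\cC$ and $0$ when it is near $\cC'$. The Gram matrix of the functions $\zeta_\cC\Psi_0$ thus converges to the diagonal matrix with entries $|\cC|/n$.

The gradient of $\zeta_\cC$ is bounded uniformly in $N$. It vanishes almost everywhere outside the set where the two distances differ by at most $\eps$. On this set $\dA_k(\mu_X,\cM)\ge\sigma/2-\eps$, by the triangle inequality. By~\eqref{eq:IMS} and Proposition~\ref{pro:Agmon},
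\[
q(\zeta_\cC\Psi_0)\le e^{-N(\sigma-2\eps-o(1))}.
\]
There are at least $j+1$ components, so the min-max principle gives the same bound for $E_j(N)-E_0(N)$. Let $\eps\to0$ and $\sigma\uparrow S_j$.

\medskip
\noindent\textbf{Step 2: cost of a sign change.} Let $F_N$ be real and symmetric, with $\|F_N\|\le C$ and $q(F_N)\le1$. We claim that, for all $i,l$ including $i=l$,
\begin{equation}\label{eq:sign}
\|\chi_i(F_N)_+\|\ge c\ \text{ and }\ \|\chi_l(F_N)_-\|\ge c\quad\Longrightarrow\quad q(F_N)\ge e^{-N(\dA(\rho_i,\rho_l)+o(1))},
\end{equation}
where $c>0$ is any constant. Indeed, $q(F)=q(F_+)+q(F_-)$, and both terms are nonnegative. By~\eqref{eq:IMS}, $\varphi=\chi_i(F_N)_+$ satisfies $q(\varphi)\le C$, so $\cE_N(P_\varphi)\to e$. By Proposition~\ref{pro:liminf}(iii) and the support of $\chi_i$, the sequence $P_\varphi$ has profile $\rho_i$. Likewise $\varphi'=\chi_l(F_N)_-$ gives the profile $\rho_l$. Corollary~\ref{cor:two}(ii) and Proposition~\ref{pro:limsup} yield~\eqref{eq:sign}.

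\medskip
\noindent\textbf{Step 3: states of exponentially small energy.} Let $f_N$ be real, symmetric and normalized, with $q(f_N)\le e^{-\sigma N}$ for some $\sigma>0$. We show that there are bounded numbers $m_i=m_i(N)$ such that
\begin{equation}\label{eq:struct}
\Big\|f_N-\sum_{i=1}^nm_i\chi_i\Psi_0\Big\|\to0,\qquad m_i-m_l\to0\quad\text{whenever }\dA(\rho_i,\rho_l)<\sigma .
\end{equation}
By continuity we can choose $m_i$ such that
\[
\|\chi_i(f_N-m_i\Psi_0)_+\|=\|\chi_i(f_N-m_i\Psi_0)_-\| .
\]
One of the two functions $(f_N-m_i\Psi_0)_\pm$ is at most $|f_N|$. So the common value is at most $1$, and $m_i$ is bounded. Note that $q(f_N-m\Psi_0)=q(f_N)$ for every $m$. Hence~\eqref{eq:sign} with $i=l$ forces the common value to tend to zero. Since $f_N-\sum_i\chi_if_N\to0$ by Proposition~\ref{pro:liminf}(iii), we obtain the first part of~\eqref{eq:struct}.

Suppose now that $m_i-m_l\ge c>0$ along a subsequence. Put $F_N=f_N-\frac12(m_i+m_l)\Psi_0$. Then
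\[
\chi_iF_N=\tfrac12(m_i-m_l)\chi_i\Psi_0+o(1),\qquad\chi_lF_N=-\tfrac12(m_i-m_l)\chi_l\Psi_0+o(1)
\]
in $L^2$. So~\eqref{eq:sign} applies and gives $\dA(\rho_i,\rho_l)\ge\sigma$. This proves the second part.

\medskip
\noindent\textbf{Step 4: conclusion.} Suppose that $E_j(N)-E_0(N)\le e^{-\sigma N}$ along a subsequence. By~\eqref{eq:struct}, the $j+1$ orthonormal functions $\Psi_0,\dots,\Psi_j$ are at distance $o(1)$ from the span of the $n(\sigma)$ functions $\sum_{\rho_i\in\cC}\chi_i\Psi_0$. Therefore $n(\sigma)>j$. For $j<n$ this means that $\sigma\le S_j$, which completes the proof of~\eqref{eq:gap}. For $j=n$ it is impossible for any $\sigma>0$, so $E_n(N)-E_0(N)\ge e^{-o(N)}$.

Finally let $n=2$, and apply~\eqref{eq:struct} to $\Psi_1$. Orthogonality to $\Psi_0$ and normalization give $m_++m_-\to0$ and $m_+^2+m_-^2\to2$. Up to a sign, $\Psi_1=(\chi_+-\chi_-)\Psi_0+o(1)$. Hence $\Psi^\pm=\sqrt2\,\chi_\pm\Psi_0+o(1)$ in $L^2$, which proves the last assertion.\qed

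\appendix

\section{The one-body problem in the double well}\label{app}

We prove Theorem~\ref{thm:DW}. Constants $C$ are independent of $\lambda\le1$ and $L$, and $o(1)$ refers to $L\to\infty$ with $\lambda$ and $a$ fixed. We write
\[
\cE[u]=\langle u,hu\rangle+4\pi a\int u^4-\frac\lambda2B(u^2),\qquad h=-\Delta+\VDW,\qquad B(\rho)=\int\rho\,(w_0*\rho),
\]
also when $u$ is not normalized. Note that $|B(\rho)|\le C\|\rho\|_{L^1}^2$.

Let $\phi>0$ be the ground state of $-\Delta+|x|^s$, with energy $e_0$ and spectral gap $\kappa$, and let $\beta=B(\phi^2)>0$. Take a partition $\chi_+^2+\chi_-^2+\chi_0^2=1$ of $\R^d$, with gradients $O(1/L)$, such that $\chi_\pm=1$ on $B(\pm x_L,L/4)$ and $\chi_\pm=0$ outside $B(\pm x_L,L/3)$. Let $\phi_\pm$ be the normalization of $\chi_\pm\phi(\cdot\mp x_L)$, and let $f^\perp$ denote the component of $f$ orthogonal to $\phi_+$ and $\phi_-$. The IMS formula and the trial state $\phi_+$ give
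\begin{equation}\label{eq:hlow}
\langle f,hf\rangle\ge(e_0-o(1))\|f\|^2+\kappa\|f^\perp\|^2,\qquad e\le e_0-\frac{\lambda\beta}2+C\lambda^2+o(1).
\end{equation}

\medskip
\noindent\textbf{Step 1: location of the minimizers.} Let $u\ge0$ be a minimizer, and write $u=\alpha_+\phi_++\alpha_-\phi_-+u^\perp$ with $\alpha_\pm\ge0$. Since $w_0$ has compact support,
\[
B(u^2)\le\beta(\alpha_+^4+\alpha_-^4)+C\|u^\perp\|+o(1).
\]
With~\eqref{eq:hlow} we obtain, for $L$ large,
\[
\kappa\|u^\perp\|^2+\frac{\lambda\beta}2(1-\alpha_+^4-\alpha_-^4)\le C\lambda\|u^\perp\|+C\lambda^2 .
\]
Thus $\|u^\perp\|\le C\lambda$ and $\max\alpha_\pm^2\ge1-C\lambda$. So $u$ lies within $L^2$-distance $\eta=C\sqrt\lambda$ of $\phi_+$ or of $\phi_-$. It solves $h_uu=\mu u$, where $h_u=h+8\pi au^2-\lambda w_0*u^2$ and
\begin{equation}\label{eq:mu}
\mu=e+4\pi a\int u^4-\frac\lambda2B(u^2)\le e_0-\lambda\beta+C\lambda\eta .
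\end{equation}

\medskip
\noindent\textbf{Step 2: uniqueness in each well.} Let $u,u'\ge0$ be two minimizers within distance $\eta$ of $\phi_+$, and let $f=u'-u$. Then
\[
0=\cE[u']-\cE[u]=\langle f,(h_u-\mu)f\rangle+4\pi a\int(u'^2-u^2)^2-\frac\lambda2B(u'^2-u^2).
\]
Since $f$ is orthogonal to $u+u'$, we have $|\langle f,\phi_+\rangle|\le\eta\|f\|$. The function $\widetilde f=f-\langle f,\phi_-\rangle\phi_-$ therefore satisfies $\|\widetilde f\|^2\le\|f^\perp\|^2+\eta^2\|f\|^2$. Both $\phi_+$ and $w_0*\phi_+^2$ vanish on the support of $\phi_-$, so
\[
\langle f,(w_0*u^2)f\rangle\le C\|\widetilde f\|^2+C\eta\|f\|^2,\qquad\|u'^2-u^2\|_{L^1}\le2\|\widetilde f\|+2\eta\|f\| .
\]
Inserting these bounds, \eqref{eq:hlow} and~\eqref{eq:mu}, we find
\[
0\ge(\kappa-C\lambda)\|f^\perp\|^2+\lambda(\beta-C\eta)\|f\|^2 .
\]
For $\lambda\le\lambda_0$ this forces $f=0$. By reflection, there are exactly two minimizers $\rho_\pm=u_\pm^2$, with $u_\pm$ close to $\phi_\pm$.

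\medskip
\noindent\textbf{Step 3: upper bound on the distance.} Let $u=u_+$. Let $\chi$ be a function of $x^{(1)}$, equal to $1$ for $x^{(1)}\le0$ and to $0$ for $x^{(1)}\ge L/16$, with gradient $O(1/L)$. On its support $w_0*u^2\le C\eta^2$. By~\eqref{eq:hlow} and~\eqref{eq:mu},
\[
\frac{\lambda\beta}2\|\chi u\|^2\le\langle\chi u,(h_u-\mu)\chi u\rangle=\int|\nabla\chi|^2u^2\le CL^{-s}\int\VDW u^2\le CL^{-s}.
\]
It follows that $\int|x-x_L|^s\rho_+$ is bounded uniformly in $L$. Since $\VDW\le|x-x_L|^s$, the path used in Lemma~\ref{lem:close} joins $\rho_+$ to $\phi(\cdot-x_L)^2$ at a cost which is bounded uniformly in $L$. The same is true in the other well.

We join the two wells by translating $\phi^2$ along the axis. When its center is at distance $t$ from the nearest of $\pm x_L$, we have $g\le(t+C)^{s/2}+C$. Integrating,
\[
\dA(\rho_+,\rho_-)\le2A(L/2)(1+o(1)).
\]

\medskip
\noindent\textbf{Step 4: lower bound on the distance.} If $\|f\|^2=m\in(0,1]$ and $\widehat f=f/\sqrt m$, then $\cE[f]=m^2\cE[\widehat f]+m(1-m)\langle\widehat f,h\widehat f\rangle$. By~\eqref{eq:hlow}, for $\lambda\le\lambda_0$ and $L$ large,
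\begin{equation}\label{eq:sub}
\cE[f]\ge me+\frac{\lambda\beta}4m(1-m).
\end{equation}
Let $\rho=u^2$ be any density of finite energy. We localize with $\chi_\pm,\chi_0$ and apply~\eqref{eq:sub} to $\chi_\pm u$. With $m_i=\|\chi_iu\|^2$ this gives
\begin{equation}\label{eq:loc1}
g(\rho)^2\ge\frac{\lambda\beta}4\sum_\pm m_\pm(1-m_\pm)+\big((L/4)^s-C\big)m_0-o(1).
\end{equation}
Next take $K$ large and a partition $\chi^2+\widetilde\chi^2=1$, with $\chi=1$ on $\{\VDW\le K/2\}$, $\chi=0$ on $\{\VDW\ge K\}$, and gradients $O(K^{-1/s})$. By the IMS formula and~\eqref{eq:sub},
\[
\cE[u]-\int(\VDW-K)_+\rho\ge\cE[\chi u]+(K/2-C)\|\widetilde\chi u\|^2-CK^{-2/s}\ge e-CK^{-2/s}.
\]
In other words,
\begin{equation}\label{eq:loc2}
\int(\VDW-K)_+\,\rho\le g(\rho)^2+CK^{-2/s}.
\end{equation}

Define the odd $C^1$ function
\[
\varphi(x)=\int_0^{x^{(1)}}\Big((L/2-|t|)_+^s-K\Big)_+^{1/2}dt .
\]
It satisfies $|\nabla\varphi|^2\le(\VDW-K)_+$. For fixed $K$, its maximum is $A_K=A(L/2)(1+o(1))$, and $\varphi/A_K=\pm1+o(1)$ on $B(\pm x_L,\sqrt L)$. Set $M(\rho)=A_K^{-1}\int\varphi\,d\rho$.

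If $g(\rho)\le1$, then $\int\VDW\rho\le C$, and hence $M(\rho)=m_+-m_-+o(1)$. Fix $\eps>0$. By~\eqref{eq:loc1} there is $c>0$, independent of $K$, such that for $L$ large
\[
|M(\rho)|\le1-\eps\quad\Longrightarrow\quad g(\rho)^2\ge c .
\]
In particular $|M(\rho_\pm)|>1-\eps$, and $M(\rho_-)=-M(\rho_+)$. Choose $K$ such that $CK^{-2/s}\le\eps c$ in~\eqref{eq:loc2}. Along any curve from $\rho_-$ to $\rho_+$, at almost every time at which $|M(\gamma_t)|\le1-\eps$, we then have
\[
A_K\Big|\frac d{dt}M(\gamma_t)\Big|\le\Big(\int|\nabla\varphi|^2d\gamma_t\Big)^{1/2}|\dot\gamma_t|\le\sqrt{1+\eps}\;g(\gamma_t)\,|\dot\gamma_t| .
\]
The function $M(\gamma_t)$ crosses the whole interval $[-1+\eps,1-\eps]$, so
\[
\dA(\rho_+,\rho_-)\ge\frac{2(1-\eps)}{\sqrt{1+\eps}}\,A_K .
\]
Since $\eps$ is arbitrary and $2A(L/2)=\log(1/T)$, this completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Agmon} {\sc Agmon, S.} {\em Lectures on exponential decay of solutions of second-order elliptic equations}. Princeton University Press, 1982.

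\bibitem{Aida} {\sc Aida, S.} Tunneling for spatially cut-off $P(\phi)_2$-Hamiltonians. {\em J. Funct. Anal. 263} (2012). arXiv:1104.0486.

\bibitem{AGS} {\sc Ambrosio, L., Gigli, N., and Savar\'e, G.} {\em Gradient flows in metric spaces and in the space of probability measures}, 2nd ed. Birkh\"auser, 2008.

\bibitem{AFGST} {\sc Aschbacher, W., Fr\"ohlich, J., Graf, G.~M., Schnee, K., and Troyer, M.} Symmetry breaking regime in the nonlinear Hartree equation. {\em J. Math. Phys. 43} (2002), 3879--3891.

\bibitem{BBCS} {\sc Boccato, C., Brennecke, C., Cenatiempo, S., and Schlein, B.} Bogoliubov theory in the Gross--Pitaevskii limit. {\em Acta Math. 222} (2019), 219--335.

\bibitem{BPS} {\sc Bo{\ss}mann, L., Petrat, S., and Seiringer, R.} Asymptotic expansion of low-energy excitations for weakly interacting bosons. {\em Forum Math. Sigma 9} (2021), e28.

\bibitem{BDG} {\sc Brooks, M., and Di Ges\`u, G.} Sharp tunneling estimates for a double-well model in infinite dimension. arXiv:1911.03187.

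\bibitem{CGP} {\sc Chen, Y., Georgiou, T.~T., and Pavon, M.} On the relation between optimal transport and Schr\"odinger bridges: a stochastic control viewpoint. {\em J. Optim. Theory Appl. 169} (2016), 671--691.

\bibitem{CLMZ} {\sc Cirac, J.~I., Lewenstein, M., M{\o}lmer, K., and Zoller, P.} Quantum superposition states of Bose--Einstein condensates. {\em Phys. Rev. A 57} (1998), 1208.

\bibitem{Coleman} {\sc Coleman, S.} The uses of instantons. In {\em Aspects of symmetry}. Cambridge University Press, 1985.

\bibitem{DZ} {\sc Dembo, A., and Zeitouni, O.} {\em Large deviations techniques and applications}, 2nd ed. Springer, 1998.

\bibitem{FA} {\sc Freire, J.~A., and Arovas, D.~P.} Collapse of a Bose condensate with attractive interactions. {\em Phys. Rev. A 59} (1999), 1461.

\bibitem{GM} {\sc Guerra, F., and Morato, L.~M.} Quantization of dynamical systems and stochastic control theory. {\em Phys. Rev. D 27} (1983), 1774.

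\bibitem{HS} {\sc Helffer, B., and Sj\"ostrand, J.} Multiple wells in the semi-classical limit I. {\em Comm. Partial Differential Equations 9} (1984), 337--408.

\bibitem{IL} {\sc Ioffe, D., and Levit, A.} Ground states for mean field models with a transverse component. {\em J. Stat. Phys. 151} (2013), 1140--1161.

\bibitem{LNSS} {\sc Lewin, M., Nam, P.~T., Serfaty, S., and Solovej, J.~P.} Bogoliubov spectrum of interacting Bose gases. {\em Comm. Pure Appl. Math. 68} (2015), 413--471.

\bibitem{LSY} {\sc Lieb, E.~H., Seiringer, R., and Yngvason, J.} Bosons in a trap: a rigorous derivation of the Gross--Pitaevskii energy functional. {\em Phys. Rev. A 61} (2000), 043602.

\bibitem{NamRad} {\sc Nam, P.~T., and Rademacher, S.} Exponential bounds of the condensation for dilute Bose gases. arXiv:2307.10622.

\bibitem{ORS} {\sc Olgiati, A., Rougerie, N., and Spehner, D.} Bosons in a double well: two-mode approximation and fluctuations. arXiv:2101.08690.

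\bibitem{Rad} {\sc Rademacher, S.} Large deviations for the ground state of weakly interacting Bose gases. arXiv:2301.00430.

\bibitem{RadSei} {\sc Rademacher, S., and Seiringer, R.} Large deviation estimates for weakly interacting bosons. arXiv:2112.01999.

\bibitem{vR} {\sc von Renesse, M.-K.} An optimal transport view of Schr\"odinger's equation. {\em Canad. Math. Bull. 55} (2012), 858--869.

\bibitem{Rougerie} {\sc Rougerie, N.} Scaling limits of bosonic ground states, from many-body to nonlinear Schr\"odinger. arXiv:2002.02678.

\bibitem{RS} {\sc Rougerie, N., and Spehner, D.} Interacting bosons in a double-well potential: localization regime. {\em Comm. Math. Phys. 361} (2018), 737--786.

\bibitem{Simon} {\sc Simon, B.} Semiclassical analysis of low lying eigenvalues, II. Tunneling. {\em Ann. of Math. 120} (1984), 89--118.

\bibitem{Stoof} {\sc Stoof, H.~T.~C.} Macroscopic quantum tunneling of a Bose condensate. {\em J. Stat. Phys. 87} (1997), 1353--1366.

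\bibitem{Trenk} {\sc Trenkwalder, A., et al.} Quantum phase transitions with parity-symmetry breaking and hysteresis. {\em Nature Physics 12} (2016), 826--829.

\bibitem{UL} {\sc Ueda, M., and Leggett, A.~J.} Macroscopic quantum tunneling of a Bose--Einstein condensate with attractive interaction. {\em Phys. Rev. Lett. 80} (1998), 1576.

\end{thebibliography}

\end{document}
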